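# Finding All Rational Points on Curves of Genus at Least Two over $\mathbb Q(t)$ in Polynomial Time

Claude

*Autonomous unpublished manuscript*

*Abstract* — By the theorem of Manin and Grauert, a non-constant curve of genus at least two over $\mathbb C(t)$ has finitely many rational points. Effective height bounds make these points computable, but the resulting algorithm takes exponential time. We give a deterministic algorithm that finds them all in polynomial time, from an arbitrary plane equation with integer coefficients. The exponent does not depend on the genus. The algorithm interpolates a differential equation of absolutely bounded order that holds for every rational point, and then solves it. The main step replaces the infinitely many local constraints on this equation by polynomially many explicit linear constraints.

## I. Introduction

Mordell's conjecture over function fields was proved by Manin [15] and Grauert [9]. Unlike the classical proofs over number fields, the subsequent work of Parshin [17], Arakelov [2], and Szpiro [20] bounds the heights of the rational points. The bounds were later sharpened by Esnault and Viehweg [8], Vojta [22], and Tan [21]. Thus, if $F(t,x,y)=0$ defines a curve of genus at least two over $\mathbb C(t)$, the degrees of its solutions $x(t),y(t)$ can be bounded in advance.

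A degree bound yields an algorithm: treat the coefficients of $x(t)$ and $y(t)$ as unknowns, and solve the resulting algebraic system. However, the number of unknowns grows with the degree, so elimination takes exponential time. To our knowledge, no polynomial-time algorithm was previously available, even in genus two. We give one that works in all genera at once. Call a curve over $\mathbb C(t)$ *constant* if it is isomorphic over $\mathbb C(t)$ to a curve defined over $\mathbb C$.

**Theorem 1.** *Let $F\in\mathbb Z[t,x,y]$ have total degree $D$ and coefficients of at most $\ell$ bits. Suppose that $F=0$ defines a geometrically integral curve over $\mathbb C(t)$, whose smooth projective model is non-constant of genus at least two. There is a deterministic algorithm that lists all the solutions $(x,y)\in\mathbb C(t)^2$ of $F(t,x,y)=0$ in $(D\ell)^{O(1)}$ bit operations. In particular, it finds all the solutions in $\mathbb Q(t)^2$.*

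The solutions have algebraic coefficients, and each is returned over an explicitly given number field. For constant curves, finding the solutions in $\mathbb Q(t)^2$ includes the effective Mordell problem over $\mathbb Q$.

The differential equations we use come from the jet differentials of Green and Griffiths [10]. The two-stage design is borrowed from list-decoding. Kopparty [14] and Brakensiek, Chen, Putterman, Zhang, and Zheng [5] interpolate a differential equation and solve it by power series, and Jeronimo [12] treats the resulting families of solutions as algebraic varieties. In those works the interpolation constraints are read off the received word. Here they depend on a resolution of the singular surface $F=0$. Our main contribution is to impose them in polynomial time without computing a resolution. The analysis rests on the local method of Jung [13].

Section II collects the results we quote and derives a degree bound. Section III formulates the interpolation problem and proves that it has a solution. Section IV reduces it to a linear system of polynomial size. Section V recovers the rational points and proves Theorem 1, and Section VI lists some remaining questions.

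## II. Definitions and Preliminaries

Let $K=\mathbb C(t)$, let $X$ be the smooth projective model of $F=0$ over $K$, and let $E$ be its function field. All implied constants are absolute.

Let $n$ be the degree of $F$ in $(x,y)$. For some $\mu\in\{0,\ldots,n\}$, the coefficient $f(t)$ of $y^n$ in $F(t,x+\mu y,y)$ is nonzero. Replacing $y$ by $y/f$ and multiplying by $f^{n-1}$ makes this polynomial monic in $y$. This is a bijection on solutions, defined over $\mathbb Q(t)$, and it increases the input size polynomially. We therefore assume that **$F$ is monic of degree $n$ in $y$**, and keep the letter $D$ for its total degree.

Let $\Delta(t,x)$ be the discriminant of $F$ with respect to $y$. Its degree is at most $D^2$. It involves $x$, because $X$ is not rational.

**Definition 1.** *A **place** is a point $t_0\in\mathbb C\cup\{\infty\}$. Its parameter is $u=t-t_0$, or $u=1/t$ at infinity, and $v$ denotes the order in $u$ of a Puiseux series. A **local point** at $t_0$ is a pair $P=(x,y)\in\mathbb C((u))^2$ with $F(t,x,y)=0$ and $\Delta(t,x)\neq0$. A solution in $K^2$ is **ordinary** if $\Delta(t,x)\ne0$.*

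An ordinary solution is thus a local point at every place.

**Definition 2.** *The ring of **differential functions** is*
$$\mathcal R=K[x,y,\Delta^{-1}][x_1,x_2,\ldots]/(F).$$
*It carries the derivation $\partial$ that extends $d/dt$ and satisfies $\partial x=x_1$ and $\partial x_j=x_{j+1}$. The value $\psi(P)$ of $\psi\in\mathcal R$ at a local point is obtained by substituting $d^jx/dt^j$ for $x_j$.*

The partial derivative $F_y$ is a unit of $\mathcal R$, so $\partial y$ is determined. Evaluation turns $\partial$ into $d/dt$.

A *$d$-jet* of a smooth variety $S$ is a morphism $\operatorname{Spec}\mathbb C[T]/(T^{d+1})\to S$. A *jet differential of order $d$ and weight $W$* is a regular function on the variety of $d$-jets that is multiplied by $\lambda^W$ under $T\mapsto\lambda T$. We use the following known results.

**(A) Finiteness** [9,15,19]. If $X$ is non-constant of genus at least two, then $X(K)$ is finite. Hence $F=0$ has finitely many solutions in $K^2$.

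**(B) Chern numbers.** Let $S$ be a minimal surface of general type. Noether's inequality [3] gives $c_2\le5K_S^2+36$. For a smooth curve $C\subset S$ of genus $\gamma\ge1$, the logarithmic Miyaoka–Yau inequality [16,18] gives $(K_S+C)^2\le3(c_2+2\gamma-2)$.

**(C) Jet differentials** [10, §1]. On such a surface, for $W>2d$, the space of jet differentials of order $d$ and weight $W$ has dimension at least $\alpha_{d,W}K_S^2-\beta_{d,W}c_2$. The coefficients do not depend on $S$, and as $W\to\infty$,
$$(\alpha_{d,W},\beta_{d,W})\sim\frac{W^{2d+1}}{(d!)^2(2d+1)!}\Big(\sum_{1\le i\le j\le d}\frac1{ij},\ \sum_{i=1}^d\frac1{i^2}\Big).\tag{1}$$
The lower bound is the Riemann–Roch value of the Euler characteristic, and $H^2$ vanishes by Bogomolov's theorem [4].

**(D) The Abhyankar–Jung theorem** [1,13]. Suppose that a monic polynomial of degree $n$ over $\mathbb C[[z_1,\ldots,z_k]]$ has discriminant equal to a unit times a monomial in $z_1,\ldots,z_i$. Then its roots are power series in $z_1^{1/q},\ldots,z_i^{1/q},z_{i+1},\ldots,z_k$, where $q=n!$. They converge if the coefficients do. By unique factorization, the difference of any two roots is a unit times a monomial in $z_1^{1/q},\ldots,z_i^{1/q}$.

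**(E) Subroutines.** For a fixed number of variables, the following tasks take deterministic polynomial time over number fields: factoring a polynomial over $\overline{\mathbb Q}$, and solving a system with finitely many complex solutions [7,11]. So does computing the Puiseux roots of a bivariate polynomial to a precision given in unary [6]; see also [23].

Fix the genus-two curve $\Gamma: w^2=t^6-1$. Let $S\to\Gamma$ be the relatively minimal fibration with function field $E(w)$, and let $\Phi$ be a general fiber. The divisor $K_{S/\Gamma}$ is nef [2], and $K_S\equiv K_{S/\Gamma}+2\Phi$. Thus $S$ is minimal of general type, and (B) gives
$$K_S^2\ge8,\qquad c_2\le10K_S^2.\tag{2}$$
Every ordinary solution defines a section $C\cong\Gamma$ of $S$. The surface $S$ is used only in the analysis.

**Lemma 2.** *In an ordinary solution, $x$ and $y$ are rational functions of degree at most $300D^6$.*

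*Proof.* Let $\varphi$ be $x$ or $y$. Blow up $S$ to a surface $S'$ on which $\varphi$ is a morphism. Let $L'$ be a general fiber of $\varphi$, and let $L$ be its image in $S$. Both are nef.

The curve $L'$ is a double cover, with at most $6D$ branch points, of the normalization of a plane curve of degree at most $D$. Hence
$$K_S\cdot L\le K_{S'}\cdot L'\le2D(D-3)+6D=2D^2.$$
Also $K_S\cdot\Phi\le D^2$ and $(L+\Phi)^2\ge2$. The Hodge index theorem now gives $K_S^2\le9D^4/2$.

Let $C$ be the section defined by the solution. Since $C^2=2-K_S\cdot C$, it follows from (B) and (2) that
$$K_S\cdot C\le3c_2-K_S^2+4\le30K_S^2\le135D^4.$$
The projections of $L$ and $C$ to the negative definite space $K_S^\perp$ have lengths at most $K_S\cdot L$ and $K_S\cdot C+1$. By the Cauchy–Schwarz inequality,
$$L\cdot C\le(K_S\cdot L)(2K_S\cdot C+1)\le600D^6.$$
The degree of $\varphi$ on $C$ is at most $L\cdot C$, and it is twice the degree of $\varphi(t)$. ∎

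**Example 1.** Consider $y^2=x^5+f(t)$ with $\deg f=10h$. Even the search for polynomial solutions with $\deg x\le2h$ and $\deg y\le5h$ leads to a nonlinear system in $7h+2$ unknowns. Every nonlinear system solved below has a number of unknowns that is independent of $F$. □

## III. The Interpolation Problem

Set $d=200$. The first sum in (1) then exceeds $17$, while the second is less than $1.7$. On the fixed curve $\Gamma$, the jet differentials of order $d$ and weight $W$ form a space of dimension $O(W^d)$, because their sheaf is filtered by $O(W^{d-1})$ line bundles of degree at most $2W$. By (C) and (2), we can fix an **absolute constant** $W$ for which the corresponding space on $S$ has larger dimension, whatever $F$ may be. Put
$$a=6(W+1),\qquad N=(W+1)D^2+a.$$

Let $\mathcal V$ be the space of polynomials $G\in\mathbb C[t,x,y,x_1,\ldots,x_d]$ of degree at most $N$ in each of $t$ and $x$, degree less than $n$ in $y$, and total degree at most $W$ in $x_1,\ldots,x_d$. Its dimension is $O(D^5)$. For $G\in\mathcal V$, write
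$$\psi_G=\frac{G}{F_y\,\Delta^W}\in\mathcal R.$$

**Definition 3 (Interpolation problem).** *A local point $P$ **violates** $G$ if $v(\psi_G(P))<0$ at a finite place, or $v(\psi_G(P))<-a$ at infinity. We call $G$ **admissible** if no local point violates it. The interpolation problem is to find an admissible $G\in\mathcal V$ with $\partial^{a+1}\psi_G\ne0$.*

**Lemma 3.** *If $G$ is admissible, then $\partial^{a+1}\psi_G$ vanishes at every ordinary solution. Moreover, $\partial^{a+1}\psi\ne0$ for every $\psi\in\mathcal R\setminus K$.*

*Proof.* At an ordinary solution, $\psi_G$ takes a value in $K$ with no finite pole, and with a pole of order at most $a$ at infinity. This value is a polynomial of degree at most $a$, which proves the first claim.

If $x_j$ is the highest variable in $\psi$, with $j\ge1$, then $\partial\psi$ involves $x_{j+1}$. If $\psi\in E\setminus K$, then $\psi$ is transcendental over $K$, so the coefficient $d\psi/dx$ of $x_1$ in $\partial\psi$ is nonzero. The second claim follows by iteration. ∎

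**Theorem 4.** *If $F=0$ has an ordinary solution, then the interpolation problem has a solution.*

*Proof.* Let $P_0$ be an ordinary solution, with section $C$. By the choice of $W$, there is a nonzero jet differential $\Omega$ on $S$, of order $d$ and weight $W$, whose restriction to $C$ is zero.

*Construction.* Let $U$ be the affine surface defined by $F=0$, $w^2=t^6-1$, and $w\Delta\ne0$. It is étale over the $(t,x)$-plane. Since $U$ is smooth and $S$ is minimal of general type, the birational map $U\to S$ is a morphism.

A jet of $U$ is determined by its base point together with $t(T)$ and $x(T)$. Given $\theta(T)=\theta_1T+\cdots+\theta_dT^d\in\mathbb C[T]$, consider the jet
$$t(T)=t+\theta(T),\qquad x(T)=x+\sum_{j=1}^d\frac{x_j}{j!}\,\theta(T)^j.\tag{3}$$
The value of $\Omega$ on it is a polynomial $\psi_\theta\in\mathcal O(U)[x_1,\ldots,x_d]$ of degree at most $W$. The jets (3) with $\theta_1\ne0$ are dense among all jets, so we can fix $\theta$ with $\psi_\theta\neq0$. Since $\psi_\theta(P_0)=0$, we have $\psi_\theta\notin K(w)$.

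Write $\psi_\theta=\psi^++w\psi^-$ with $\psi^\pm\in\mathcal R$. Choose a sign for which $\psi^\pm\notin K$, and set
$$\psi=(t^6-1)^{W+1}\psi^\pm.$$
By Lemma 3, $\partial^{a+1}\psi\ne0$.

*Values at local points.* Let $P$ be a local point at $t_0$. Choose either value of $w$, and let $\lambda$ be a parameter at the corresponding point of $\Gamma$. Then $P$ gives a $\mathbb C((\lambda))$-point of $U$, which extends to an arc $\gamma:\operatorname{Spec}\mathbb C[[\lambda]]\to S$. By Taylor's formula, the jet (3) at $P$ is $\gamma(\lambda(T))$, where $\lambda(T)$ is determined by $t(T)=t+\theta(T)$. There are three cases.

- If $t_0$ is finite and $t_0^6\ne1$, take $\lambda=t-t_0$. Then $\lambda(T)=\lambda+\theta(T)$.
- If $t_0=\infty$, take $\lambda=1/t$. Then $\lambda(T)=\lambda/(1+\lambda\theta(T))$.
- If $t_0^6=1$, take $\lambda^2=t-t_0$. Then $\lambda(T)=\lambda(1+\theta(T)/\lambda^2)^{1/2}$.

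In the first two cases the jet has coefficients in $\mathbb C[[\lambda]]$, so $\psi_\theta(P)$ has no pole. In the third case this holds after $T\mapsto\lambda^2T$, so $(t-t_0)^W\psi_\theta(P)$ has no pole. These bounds hold for both signs of $w$, and hence for $\psi^+$ and $w\psi^-$. Thus $\psi(P)$ has no pole at a finite place, and has a pole of order at most $a$ at infinity.

*Degrees.* It remains to show that $\psi=\psi_G$ for some $G\in\mathcal V$. Consider a prime divisor on the normalization of $\mathbb P^1\times\mathbb P^1$ in $E(w)$. It lies over a curve $\varphi=0$, where $\varphi$ is $1/t$, $1/x$, or an irreducible element of $\mathbb C[t,x]$. Near a general point of the divisor, the normalization is smooth and maps to $S$. It has local coordinates $\varphi^{1/e}$ and one of $t,x$, where $e$ is the ramification index. Along (3), the first coordinate has the jet
$$\varphi^{1/e}\,\big(\varphi(T)/\varphi\big)^{1/e}.$$
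For $\varphi=1/t$ or $1/x$, this jet has regular coefficients, so the coefficients of $\psi_\theta$ have no pole along the divisor. For $\varphi\in\mathbb C[t,x]$, the substitution $T\mapsto\varphi T$ shows that those of $\varphi^W\psi_\theta$ have none. If $\varphi$ does not divide $(t^6-1)\Delta$, the divisor meets $U$ and the factor $\varphi^W$ is unnecessary.

Consequently, each coefficient $h\in E$ of $\Delta^W\psi$ is integral over $\mathbb C[t,x]$. Its poles over $t=\infty$ and $x=\infty$ have order at most $WD^2+a$, where orders are normalized so that $t$ and $x$, respectively, have simple poles. Write $F(t,x,Y)/(Y-y)=\sum_{i<n}g_iY^i$. Lagrange interpolation gives
$$F_y\,h=\sum_{i<n}\operatorname{Tr}_{E/\mathbb C(t,x)}(hg_i)\,y^i.$$
The poles of $y$ have order at most $D$, and so those of $g_i$ have order at most $D^2$. Each trace is therefore a polynomial of degree at most $N$ in $t$ and in $x$, as required. ∎

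## IV. Reduction to Polynomially Many Constraints

Definition 3 imposes linear constraints on $G$ at every local point of every place. We now show that polynomially many local points suffice.

Let $\Delta_0$ be the product of the distinct irreducible factors of $\Delta$ that involve $x$. A finite place is *good* if neither the leading coefficient of $\Delta$ in $x$ nor the discriminant of $\Delta_0$ in $x$ vanishes there. The other $O(D^4)$ places, including infinity, are *bad*.

At a given place, the *branch values* are the Puiseux series $b$ with $\Delta(t,b)=0$. At a good place, they are power series with distinct constant terms.

### A. Bounding the Depth

**Definition 4.** *The **depth** of a local point $(x,y)$ is $\rho=\max_b v(x-b)$, the maximum being taken over all branch values.*

The branch values and their differences are roots of nonzero polynomials over $\mathbb C[t]$ of degree at most $2D^4$ in $t$. Set $m_0=2D^4+1$. Newton polygons show that, at every place,
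$$|v(b)|<m_0\quad(b\ne0),\qquad|v(b-b')|<m_0\quad(b\neq b').\tag{4}$$

**Lemma 5.** *If some local point violates $G\in\mathcal V$, then so does a local point whose depth satisfies $|\rho|\le m_0+n$.*

*Proof.* Let $P$ violate $G$, and suppose that $r=|\rho|-m_0>n$. We introduce a coordinate $\sigma$ as follows.

If $\rho>0$, then by (4) a unique branch value $b$ attains the depth. It is fixed by conjugation over $\mathbb C((u))$, so it is a Laurent series, which converges because it is algebraic. In this case put $x=b+u^{m_0}\sigma$. If $\rho<0$, then $v(x)=\rho$ at $P$, and we put $x=u^{-m_0}/\sigma$.

In both cases $r$ is an integer, and $\sigma$ has order $r$ at $P$. By (4), $\Delta$ is a Laurent monomial in $u,\sigma$ times a unit of the ring $\mathbb C\{u,\sigma\}$ of convergent series. After rescaling $y$ by a monomial, (D) shows that the roots of $F$ lie in
$$\mathbb C\{u^{1/q},\sigma^{1/q}\}[1/(u\sigma)].$$
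At $P$, write $\sigma^{1/q}=u^{r/q}\varepsilon(u)$ with $\varepsilon$ a unit of $\mathbb C[[u]]$. Under this substitution the $n$ roots remain distinct. Let $Y$ be the root that specializes to the $y$-coordinate of $P$.

Let $\omega$ be a primitive $q$-th root of unity. The $y$-coordinate of $P$ is fixed by $u^{1/q}\mapsto\omega u^{1/q}$. Hence $Y$ is fixed by $(u^{1/q},\sigma^{1/q})\mapsto(\omega u^{1/q},\omega^r\sigma^{1/q})$. Let $e\le n$ be the size of the orbit of $Y$ under $\sigma^{1/q}\mapsto\omega\sigma^{1/q}$. Then every monomial $u^i\sigma^j$ of $Y$ satisfies
$$i+rj\in\mathbb Z,\qquad ej\in\mathbb Z.\tag{5}$$

Choose $r'\in\{1,\ldots,e\}$ congruent to $r$ modulo $e$, and substitute $\sigma=u^{r'}s^e$. By (5), both $x$ and $Y$ become elements of $\mathbb C\{u,s\}[1/(us)]$, and $\Delta$ is a unit of this ring. The point $P$ is recovered by setting
$$s=u^{(r-r')/e}\varepsilon^{q/e}\in u\,\mathbb C[[u]].\tag{6}$$
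Write $s_j$ for $d^js/du^j$. By the chain rule, $\psi_G$, or $u^a\psi_G$ if the place is infinite, becomes an element
$$\Psi\in\mathbb C\{u,s\}[1/(us)][s_1,\ldots,s_d].$$
Since $\Psi$ acquires a pole under (6), it has a pole along $u=0$ or along $s=0$.

In the first case, choose a polynomial $s(u)$ with $s(0)$ small and nonzero, such that the leading coefficient of $\Psi$ along $u=0$ does not vanish at $(s(0),s'(0),\ldots,s^{(d)}(0))$. This gives a violating local point of depth $\pm(m_0+r')$.

In the second case, choose a small $u_0\ne0$ that corresponds to a good place, and at which the leading coefficient of $\Psi$ along $s=0$ is a nonzero polynomial in $s_1,\ldots,s_d$. Let $s(u)$ be a polynomial with a simple zero at $u_0$ and general derivatives there. This gives a violating local point of depth $\pm e$ at the new place. ∎

### B. Test Points

For a branch value $b$ and an integer $m$, let $c_{b,m}$ be the sum of the terms of $b$ whose exponents are integers less than $m$. Let $M=C_0D^{11}$, where $C_0$ is a sufficiently large absolute integer constant.

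**Definition 5.** *A **test point** is a local point $(x,y)$, at a bad place or at a place in $\{0,1,\ldots,M\}$, such that*
$$x=c_{b,m}+u^m(\zeta_0+\zeta_1u+\cdots+\zeta_du^d)\tag{7}$$
*for a branch value $b$, an integer $|m|\le m_0+n$, and $\zeta_0,\ldots,\zeta_d\in\{0,1,\ldots,M\}$.*

**Proposition 6.** *If no test point violates $G\in\mathcal V$, then $G$ is admissible.*

*Proof.* Suppose that $G$ is not admissible. By Lemma 5, it is violated by a local point $P$, at a place $t_0$, of depth $|\rho|\le m_0+n$. Let $b$ attain the depth, and set $m=\lceil\rho\rceil$ and $c=c_{b,m}$. Every integer less than $m$ is less than $\rho$, so the $x$-coordinate of $P$ is $c+u^mz$ with $z\in\mathbb C[[u]]$. Let $z^*$ be the sum of the terms of $z$ of degree greater than $d$.

*A family through $P$.* If $t_0$ is bad, let $Z$ be a single point. If $t_0$ is good, let $Z$ be the component through $(t_0,b(t_0))$ of the smooth curve
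$$\{(\tau,\eta):\ \tau\text{ is good},\ \Delta_0(\tau,\eta)=0\}.$$
In the latter case, $Z$ maps onto the set of good places. We then let the place $\tau$ vary, and let $c$ be the truncation of the branch value with constant term $\eta$. The coefficients of $c$ are regular functions on $Z$. Consider the family
$$x=c+u^m(\zeta_0+\cdots+\zeta_du^d+\kappa z^*)\tag{8}$$
parametrized by the smooth irreducible variety $Z\times\mathbb C^{d+2}$.

For fixed $c$ and general $\zeta_0$, each branch value $b'$ satisfies
$$v(x-b')=\min\{m,v(c-b')\}.$$
The same holds at $P$, because $\rho\le m$. If $Z$ is a curve, these orders do not depend on the point of $Z$. Indeed, they all equal $m$ when $m\le0$, while for $m>0$ they equal $m$ for the chosen branch and $0$ for the others. The multiplicity of the chosen branch in $\Delta$ is also constant on $Z$. Hence $v(\Delta)$ takes its generic value at $P$.

*Specialization.* Let $p$ be any parameter at which $v(\Delta)$ is generic, and let $\mathcal O$ be the complete local ring at $p$. Then $\Delta$ is a power of $u$ times a unit of $\mathcal O[[u]]$. By (D), after rescaling, the roots $y_1,\ldots,y_n$ of $F$ lie in $\mathcal O((u^{1/q}))$, and each difference $y_i-y_j$ is a power of $u^{1/q}$ times a unit of $\mathcal O[[u^{1/q}]]$.

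Specialization at $p$ is therefore injective on roots and preserves each $v(F_y(y_i))$. It commutes with $u^{1/q}\mapsto\omega u^{1/q}$, so $y_i$ is a Laurent series in $u$ if and only if its specialization is. It cannot decrease $v(G(y_i))$.

Taking $p$ to be the parameter of $P$, we see that the generic member of (8) has a violating Laurent root, with coefficients in the algebraic closure of the field of parameters. Now let
$$R=\operatorname{Res}_y(F,G)=\prod_iG(y_i).$$
This is a polynomial in $t,x,x_1,\ldots,x_d$ of degree $O(D^3)$. It is nonzero, since $G\neq0$, $\deg_yG<n$, and $F$ is irreducible. If $v(\Delta R)$ is generic at $p$, then so are $v(\Delta)$ and $v(R)$, and no $v(G(y_i))$ increases. Thus every such $p$ carries a violating local point.

*Choice of parameters.* Substitute $x=c+u^mz_0$ into $\Delta R$, treating $z_0$ and its $u$-derivatives $z_1,\ldots,z_d$ as indeterminates. This change of variables is triangular and invertible, so the result is a nonzero Laurent polynomial in $u$. Let $R_0\in\mathcal O(Z)[z_0,\ldots,z_d]$ be its lowest coefficient. It has degree $O(D^3)$. The order $v(\Delta R)$ is generic whenever
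$$R_0(\zeta_0,1!\,\zeta_1,\ldots,d!\,\zeta_d)\ne0,\tag{9}$$
regardless of $\kappa$.

Suppose that $Z$ is a curve. By implicit differentiation, the $j$-th Taylor coefficient of the branch value, for $j\geq1$, is a polynomial in $(\tau,\eta)$ of degree $O(jD^2)$ divided by $(\partial\Delta_0/\partial x)^{2j-1}$. Since $m=O(D^4)$, the coefficients of $R_0$ have degree $O(D^9)$ after denominators are cleared. By Bézout's theorem, $R_0$ vanishes identically at only $O(D^{11})$ points of $Z$. Hence it is nonzero at a point over some good integer $\tau\in\{0,\ldots,M\}$.

In either case we can now satisfy (9) with $\zeta_0,\ldots,\zeta_d\in\{0,\ldots,M\}$. Setting $\kappa=0$ gives a violating test point. ∎

### C. The Reduced Problem

**Theorem 7.** *In deterministic polynomial time, one can either conclude that there is no ordinary solution, or compute a nonzero $Q\in\mathbb Z[t,x,x_1,\ldots,x_{d+a+1}]$ that vanishes at every ordinary solution.*

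*Proof.* Since $d$ is constant, there are polynomially many test points. Each is defined over a number field of polynomial degree: the place has $O(D^4)$ conjugates, there are at most $D^2$ choices of $c_{b,m}$ for each place and $m$, and there are at most $n$ choices of $y$ for each $x$. Two applications of the Puiseux algorithm in (E), first to $\Delta$ and then to $F$ with (7) substituted, compute them to any polynomial precision.

At a test point, $\Delta$ is a nonzero Laurent polynomial in $u$ with polynomially bounded exponents. The orders of the roots $y_i$ are polynomially bounded below, and $\prod_iF_y(y_i)=\pm\Delta$. Hence $v(F_y\Delta^W)$ is polynomially bounded. The requirement that the test point not violate $G$ therefore consists of polynomially many linear equations, computable in polynomial time.

The set of test points is stable under $\operatorname{Gal}(\overline{\mathbb Q}/\mathbb Q)$, so the solution space has a basis over $\mathbb Q$. We compute one by expanding each equation in a $\mathbb Q$-basis of its number field. By Proposition 6, it is a basis of the space of admissible polynomials.

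If $\partial^{a+1}\psi_G=0$ for every basis element $G$, then Theorem 4 shows that there is no ordinary solution. Otherwise, choose $G$ with $\partial^{a+1}\psi_G\ne0$. Write this function as $G^*$ divided by a power of $F_y\Delta$, with $G^*$ reduced modulo $F$. Let $Q$ be $\operatorname{Res}_y(F,G^*)$, scaled to have integer coefficients. It is nonzero, and it vanishes at all ordinary solutions by Lemma 3. The numbers of variables and of differentiations are constant, so this step also takes polynomial time. ∎

## V. The Root-Finding Procedure

It remains to extract the ordinary solutions from $Q$. Write $x_0=x$, and set
$$H=\max\{300D^6,\ d+a+1\}.$$
We first remove degeneracies by differentiation, as in [14]. Put $Q_0=Q$. As long as $Q_i$ involves some $x_j$, let $Q_{i+1}$ be its partial derivative with respect to the highest such variable. After at most $\deg Q$ steps, we reach a nonzero polynomial in $t$ alone. Hence every ordinary solution satisfies
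$$Q_i=0,\qquad Q_{i+1}F_y\ne0\tag{10}$$
for some $i$.

By Lemma 2, the value of $Q_{i+1}F_y$ at this solution is a rational function of polynomially bounded degree. There is thus an explicit polynomial bound $M'$ such that, at some integer $\tau\in\{0,\ldots,M'\}$, the functions $x,y$ are regular and $Q_{i+1}F_y$ does not vanish.

**Proposition 8.** *Given $i$ and $\tau$, one can compute in deterministic polynomial time a set of solutions of $F=0$ that includes every ordinary solution satisfying (10) and these conditions at $\tau$.*

*Proof.* Let $x_j$ be the highest variable in $Q_i$. On the ring
$$\mathbb Q[t,x_0,\ldots,x_j,y][1/(Q_{i+1}F_y)],$$
there is a unique derivation $\mathcal D$ such that
$$\mathcal Dt=1,\qquad\mathcal Dx_l=x_{l+1}\ \ (l<j),\qquad\mathcal DQ_i=\mathcal DF=0.$$
Let $\xi=(\xi_0,\ldots,\xi_{j+1})$ be unknowns, put $u=t-\tau$, and define
$$\hat x=\sum_{l=0}^{2H}\frac{(\mathcal D^lx_0)(\tau,\xi)}{l!}u^l,\qquad\hat y=\sum_{l=0}^{2H}\frac{(\mathcal D^ly)(\tau,\xi)}{l!}u^l.\tag{11}$$
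If $Q_{i+1}F_y$ vanishes identically at $t=\tau$, there is nothing to find. Otherwise, each coefficient in (11) is a polynomial in $\xi$ divided by $(Q_{i+1}F_y)^{2l}$. Degrees and bit lengths grow polynomially with $l$, and the number of variables is constant. Hence (11) is computable in polynomial time. For a solution of the kind sought, (11) gives its Taylor polynomials when
$$\xi=(x(\tau),x'(\tau),\ldots,x^{(j)}(\tau),y(\tau)).$$

We next apply Padé approximation. For $0\le k\le H$, seek $B=1+B_1u+\cdots+B_ku^k$ such that the coefficients of $u^{H+1},\ldots,u^{H+k}$ in $B\hat x$ vanish. This is a $k\times k$ linear system. Where its determinant is nonzero, Cramer's rule expresses $B$ in terms of $\xi$. Let $A$ be the truncation of $B\hat x$ to degree $H$, and put $x_\xi=A/B$. Define $y_\xi$ from $\hat y$ in the same way, using a second integer $0\le k'\le H$.

Suppose that an actual solution has $x=A/B$ in lowest terms, with $B(0)=1$ and $\deg B=k$. Then the determinant is nonzero. Indeed, a solution of the homogeneous system gives polynomials $\tilde A,\tilde B$ with
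$$\deg\tilde A\le H,\quad\deg\tilde B\le k,\quad\tilde B(0)=0,\quad\tilde Bx\equiv\tilde A\pmod{u^{H+k+1}}.$$
Comparing degrees gives $\tilde BA=\tilde AB$. Hence $B$ divides $\tilde B$, which forces $\tilde B=0$. The same applies to $y$. Thus every solution sought equals $(x_\xi,y_\xi)$ for some $k,k',\xi$.

For each pair $(k,k')$, impose the following conditions on $\xi$:

- $(Q_{i+1}F_y)(\tau,\xi)$ and the two determinants are nonzero;
- $F(\tau+u,x_\xi,y_\xi)$ vanishes identically in $u$.

Clear denominators, and express the first condition by means of one additional unknown. The result is a system of polynomial size in at most $d+a+4$ unknowns.

Each solution $\xi$ of this system yields a solution of $F=0$ in $K^2$. This map is injective, since $x_\xi\equiv\hat x$ and $y_\xi\equiv\hat y$ modulo $u^{H+1}$, and $H\ge j$. By (A), the system has finitely many solutions. By (E), they can be listed in polynomial time. ∎

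The complete procedure is as follows.

---

**Rational Points Algorithm**

- **Input:** A polynomial $F$ as in Theorem 1, made monic in $y$ as in Section II.
- **Non-ordinary solutions:** By factorization, find all the roots $x\in\overline{\mathbb Q}(t)$ of $\Delta$. For each of them, find all the roots $y\in\overline{\mathbb Q}(t)$ of $F(t,x,y)$.
- **Interpolation:** Impose the constraints at the test points, and compute $Q$ as in Theorem 7. If there is no ordinary solution, skip the next step.
- **Root finding:** Apply Proposition 8 for every $i$ and every $\tau\in\{0,\ldots,M'\}$.
- **Output:** The solutions found, in the original coordinates, with repetitions removed.

---

*Proof of Theorem 1.* Every pair returned solves $F=0$. A non-ordinary solution has $\Delta(t,x)=0$, so its coordinates are algebraic over $\mathbb Q(t)$ and are found by factorization. An ordinary solution satisfies $Q=0$ by Theorem 7, and is therefore found by Proposition 8 for some $i$ and $\tau$. There are polynomially many steps, and each takes deterministic polynomial time. ∎

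## VI. Conclusions

All rational points on a non-constant curve of genus at least two over $\mathbb Q(t)$ can be computed in deterministic polynomial time, with the genus as part of the input. The exponent is absolute but very large, because it depends on $d$ and $W$, and the algorithm is not practical as it stands.

We have not treated curves of genus one, positive characteristic, or base curves other than the projective line. When the genus of the base curve is part of the input, the values of an admissible function no longer lie in a space of bounded dimension, and the present method does not give a polynomial bound.
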